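# A direct proof of the stable trace formula for Shimura varieties of abelian type

Claude

*Autonomous unpublished manuscript*

## Abstract

Kisin, Shin and Zhu computed the Frobenius–Hecke traces on the compactly supported cohomology of a Shimura variety of abelian type, at hyperspecial primes, by elliptic parts of stable trace formulas. We give a short proof of their theorem. We extend the notion of isogeny from Hodge type to abelian type and count fixed points directly, without Galois gerbs or any form of the Langlands–Rapoport conjecture.

## Introduction

### 0.1. The main results

Langlands proposed to study the cohomology of a Shimura variety by comparing a Lefschetz formula modulo $p$ with the Arthur–Selberg trace formula. Kottwitz [Kot90] turned this proposal into a precise identity involving endoscopic groups. For compactly supported cohomology and all Shimura varieties of abelian type, the identity is the main theorem of the monograph [KSZ].

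Let $(G,X)$ be a Shimura datum with reflex field $E$, and let $Z$ be the center of $G$. Let $K_p\subset G(\mathbb Q_p)$ be hyperspecial, and let $\Phi_{\mathfrak p}$ be a geometric Frobenius element at a place $\mathfrak p\mid p$ of $E$. Fix $\ell\ne p$ and an irreducible algebraic representation $\xi$ of $G$ over $\overline{\mathbb Q}_\ell$. We assume that $\xi$ is trivial on $Z(\mathbb Q)\cap K$ for small levels $K$, so that it defines local systems. For a Hecke operator $f=1_{K_p}f^p$, put
$$T(m,f)=\sum_i(-1)^i\operatorname{tr}\bigl(f\times\Phi_{\mathfrak p}^m\mid H^i_c(\mathrm{Sh}_{\overline E},\xi)\bigr).$$

**Theorem 1** ([KSZ, Theorem 1]; see §5.4). *Suppose that $(G,X)$ is of abelian type. Then, once $m$ is large enough,*
$$T(m,f)=\sum_{\mathfrak e}\iota(\mathfrak e)\,ST^{H_1}_{\mathrm{ell}}(f^{H_1}),$$
*the sum being over isomorphism classes of elliptic endoscopic data of $G$.*

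The terms on the right are recalled in §5.1. There is no condition on $p$, on $G_{\rm der}$ or on $Z$. We deduce Theorem 1 from a count that is already written in terms of $\kappa$-orbital integrals.

**Theorem 2** (see Theorem 1.5). *Under the same hypotheses,*
$$T(m,f)=\tau_K(G)\sum_{\gamma\in\Sigma/\!/\Lambda_1}\ \sum_{\kappa\in\mathfrak K(\gamma)}N(\gamma,\kappa).$$

Here $\Sigma$ is the set of $\mathbb R$-elliptic stable classes in a $z$-extension of $G$, the group $\Lambda_1$ is central, and $N(\gamma,\kappa)$ is a product of local terms.

### 0.2. Earlier work

Kottwitz counted points for PEL types A and C [Kot92], and stabilized the expected count when $G_{\rm der}$ is simply connected [Kot90]. Kisin [Kis17] described the isogeny classes for Hodge type. For abelian type he proved the conjecture of Langlands and Rapoport [LR87] up to an unspecified twist $\tau$ in each class. Lee [Lee24] used Kisin's geometric results to obtain the count for Hodge type.

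The only earlier proof we know for abelian type is that of [KSZ], which proceeds by controlling $\tau$. It constructs integral special points from Breuil–Kisin modules with parahoric structure, matches isogeny classes with morphisms of Galois gerbs, transports the matching to abelian type, and extracts a point count from it. The announced Hodge conjecture for CM abelian varieties [OAI26] suggests a motivic way to remove $\tau$; see the postscript of [KSZ] and [Mil26].

We use neither [OAI26] nor any result of [KSZ]. Our main inputs are also inputs of [KSZ]: the integral models, Kisin's theorem for Hodge type (Theorem 2.6), the Lefschetz formula, and the local endoscopic identities (§5.1). We do not recover the Langlands–Rapoport–$\tau$ theorem of [KSZ], which our argument makes unnecessary for Theorem 1.

### 0.3. Outline of the proof

The proof rests on three observations.

**Determinants.** We choose the auxiliary datum $G'$ of Hodge type so that its abelian varieties contain a constant CM factor on which $G'^{\rm ab}$ acts faithfully. An isogeny modulo $p$ then has a rational determinant. The isogenies of determinant one form a groupoid attached to $D=G'_{\rm der}$. Enlarging its center from $Z_D$ to $Z$ defines isogenies for $G$.

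**The Hasse principle.** The group $D$ satisfies the Hasse principle. It follows that every isogeny for $G$ is the product of an isogeny of determinant one and an isogeny defined in characteristic zero (Proposition 3.4). This one factorization transfers uniformization and CM lifting from $G'$ to $G$.

**Special base points.** The Frobenius structures in a given stable class are the twists of one special point. Fourier inversion on the group of twists produces $\kappa$-orbital integrals at once. At a special point the contributions of $p$ and $\infty$ to the phase are $-\mu_h$ and $\mu_h$, so they cancel.

Several ingredients are borrowed. The fiber product with a Serre torus is Deligne's [Del82], and [KSZ] uses it for another purpose. The group $\widetilde G$ of §2.2 is a variant of constructions in [Kis10] and [Lov17], and changing the center is a form of Kisin's twisting of abelian varieties [Kis10, §3]. Comparing isogeny classes through a common torus is the method of [LR87, §5], [Kis17, §4.4] and [Lee24]. Lemma 4.4 follows [LR87]. The stabilization is Kottwitz's, with the test functions of [KSZ].

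### Organization

In §1 we state the point counting formula, and in §2 we collect what is needed for Hodge type. Isogenies for abelian type are constructed in §3. Theorem 2 is proved in §4 and Theorem 1 in §5.

### Conventions

- Reductive groups are connected. We write $\Gamma$ and $\Gamma_v$ for the Galois groups of $\mathbb Q$ and $\mathbb Q_v$, and $M(\mathbb Q)_+$ for the preimage of $M^{\rm ad}(\mathbb R)^+$.
- We fix $\overline{\mathbb Q}_p\cong\mathbb C\cong\overline{\mathbb Q}_\ell$ inducing $\mathfrak p$. We put $r=[E_{\mathfrak p}:\mathbb Q_p]$ and $n=mr$.
- We put $W=W(\overline{\mathbb F}_p)$ and $L=W[1/p]$, with Frobenius $\sigma$. The $\Gamma_p$-average of a cocharacter $\lambda$ of a torus is $\lambda^\diamond$.
- $B(M)$, $\kappa_M$, $\nu_b$ and $J_b$ have their usual meanings. A group $M$ unramified at $p$ and its chosen reductive $\mathbb Z_{(p)}$-model share a letter, and $w:M(L)\to\pi_1(M)$ is the Kottwitz homomorphism.
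- The Hodge cocharacter of any Shimura datum is written $\mu$, and
$$X_M(b)=\{y\in M(L)/M(W):y^{-1}b\sigma(y)\in M(W)\mu(p)^{-1}M(W)\},\qquad \Phi=(b\sigma)^r.$$
The $p^r$-Frobenius on $\overline{\mathbb F}_p$-points is also written $\Phi$.
- Signs are those of [KSZ]. Thus $\mu$ has weights $0,1$ on $H_1$ of an abelian variety, and for a torus geometric Frobenius acts by the reflex norm of a uniformizer.

## 1. The point counting formula

In this section we fix group-theoretic notation and state Theorem 2 precisely.

**1.1.** We use four standard facts. Let $M$ be reductive over $\mathbb Q$.

**(G1)** If $M$ is unramified at $p$, then $M(\mathbb Q)$ is dense in $M(\mathbb R)\times M(\mathbb Q_p)$ [San81, Cor. 3.5]. In particular $w(M(\mathbb Q)_+)=w(M(\mathbb Q_p))=\pi_1(M)^\sigma$ [Kot97, §7.7].

**(G2)** Every class in $H^1(\mathbb Q,M)$ comes from a maximal torus [Bor98, Thm. 5.10].

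**(G3)** The map $H^1(\mathbb Q,M)\to H^1_{\rm ab}(\mathbb Q,M)$ induces a bijection between the classes trivial at $\infty$ [Bor98, Thm. 5.12]. Its target is $H^1(\mathbb Q,M^{\rm ab})$ if $M_{\rm der}$ is simply connected, and $H^2(\mathbb Q,N)$ if $M=M_{\rm sc}/N$.

**(G4)** If $T$ is a maximal torus of a real reductive group $C$ with $C^{\rm ad}$ anisotropic, then $H^1(\mathbb R,T)\to H^1(\mathbb R,C)$ has trivial kernel [Kis17, Lem. 4.4.5].

**1.2.** Let $K=K_pK^p$, where $K^p$ is small and neat and $f^p$ is $K^p$-bi-invariant. Put $Z_K=Z(\mathbb A_f)\cap K$ and $\Lambda=Z(\mathbb Q)\cap K$. Give $Z_K$ volume $1$ and fix a Haar measure on $Z(\mathbb R)$. If $Z$ is central in $M$ and $Z_M/Z$ is anisotropic, put
$$\tau_K(M)=\operatorname{vol}\bigl(M(\mathbb Q)\backslash M(\mathbb A)/Z_KZ(\mathbb R)\bigr)$$
for the Tamagawa measure on $M(\mathbb A)$. Its ratio to the Tamagawa number $\tau(M)$ does not depend on $M$.

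Fix a $z$-extension $1\to Z_1\to G_1\to G\to1$ unramified at $p$. Thus $Z_1$ is an induced torus and $G_{1,\rm der}$ is simply connected. We write $\bar g$ for the image in $G$ of $g\in G_1$. Since $X_*(Z_1)$ is a permutation module, the conjugacy class of $\mu$ has a lift $\mu_1$ defined over $E_{\mathfrak p}$. We fix one and use it to define $X_{G_1}(b)$.

Let $\Lambda_1\subset G_1(\mathbb Q)$ be the preimage of $\Lambda$. A sum over $A/\!/\Lambda_1$ is a sum over the $\Lambda_1$-orbits in $A$, each weighted by the inverse order of its stabilizer. If $\Lambda$ is replaced by a subgroup of index $a$, such sums are multiplied by $a$ and $\tau_K$ is divided by $a$. So we are free to shrink $K^p$.

For a semisimple element $\gamma$ of a reductive group over $\overline L$, let $\operatorname{val}(\gamma)$ be the fractional cocharacter, of any torus containing $\gamma$, with $\langle\chi,\operatorname{val}(\gamma)\rangle=v_p(\chi(\gamma))$ for all characters $\chi$. It is central in the centralizer of $\gamma$.

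**Lemma 1.3.** *Let $M$ be unramified, $b\in M(L)$, and $\gamma\in J_b(\mathbb Q_p)$ semisimple. If $\gamma^{-1}(b\sigma)^k$ fixes a point of $M(L)/M(W)$, then $\operatorname{val}(\gamma)=k\nu_b$.*

*Proof.* Take a faithful representation and decompose its isocrystal according to the slope $\lambda$ and the valuation $a$ of the eigenvalues of $\gamma$. The operators $\gamma^{-j}(b\sigma)^{kj}$, $j\in\mathbb Z$, all preserve one lattice. This forces $a=k\lambda$ on every piece. ∎

**1.4.** Let $\Sigma$ be the set of stable classes of semisimple $\mathbb R$-elliptic elements of $G_1(\mathbb Q)$. In $G_1$, stable conjugacy is geometric conjugacy and semisimple elements have connected centralizers. Let $\gamma$ represent a class in $\Sigma$, with centralizer $I_0$. Let $s$ represent an element $\kappa$ of the finite group
$$\mathfrak K(\gamma)=\Bigl(\bigcap_vZ(\widehat I_0)^{\Gamma_v}Z(\widehat G_1)\Bigr)\Big/Z(\widehat G_1).$$
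Volumes and orbital integrals are taken modulo $Z_1$. The local factors of the Tamagawa measure of $I_0/Z_1$ are transported to its inner forms, and $e(\cdot)$ is the Kottwitz sign.

*Away from $p$ and $\infty$.* For finite $v$, let $\mathfrak D_v=\ker(H^1(\mathbb Q_v,I_0)\to H^1(\mathbb Q_v,G_1))$. Its elements are characters of $Z(\widehat I_0)^{\Gamma_v}$, which we extend trivially to $Z(\widehat G_1)$. An element $a\in\mathfrak D^p=\bigoplus_{l\neq p}\mathfrak D_l$, represented by $g^{-1}\,{}^\tau g$, gives a conjugacy class $\gamma_a=g\gamma g^{-1}$ in $G_1(\mathbb A_f^p)$, with centralizer $I_a$. Put
$$N^p(\gamma,s)=\sum_{a\in\mathfrak D^p}\langle a,s\rangle\,e(I_a)\,O_{\gamma_a}(f^p).$$

*At $p$.* Let $\mathcal B(\gamma)$ be the set of $b\in B(I_0)$ with $n\nu_{\bar b}=\operatorname{val}(\bar\gamma)$ and $\kappa_{G_1}(b)=-\mu_1$. These classes are basic and have a common Newton point. Basic classes are classified by $\kappa_{I_0}$ [Kot85, §5], so $\mathcal B(\gamma)$ is empty or a $\mathfrak D_p$-torsor.

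Let $\alpha_p(b)$ be the character equal to $\kappa_{I_0}(b)$ on $Z(\widehat I_0)^{\Gamma_p}$ and to $-\mu_1$ on $Z(\widehat G_1)$. With $J_b$ formed in $I_0$, let $\Omega(\gamma,b)$ be the mass of the $J_b(\mathbb Q_p)$-set
$$\{y\in X_G(\bar b):\bar\gamma y=\Phi^my\}.$$
By mass we mean the sum, over the orbits, of the inverse volumes of the stabilizers. Put
$$N_p(\gamma,s)=\sum_{b\in\mathcal B(\gamma)}\langle\alpha_p(b),s\rangle\,e(J_b)\,\Omega(\gamma,b).$$

*At $\infty$.* Choose $h\in X$ factoring through the image of an elliptic maximal torus of $I_{0,\mathbb R}$, and let $\mu_{h,1}$ be the lift of $\mu_h$ conjugate to $\mu_1$. Its restriction $\alpha_\infty$ to $Z(\widehat I_0)^{\Gamma_\infty}Z(\widehat G_1)$ is independent of the choices [Kot90, Lem. 5.1]. Let $I_\infty$ be the inner form of $I_{0,\mathbb R}$ anisotropic modulo $Z_{G_1}$. Put $v_\infty=\operatorname{vol}(Z_{G_1}(\mathbb R)\backslash I_\infty(\mathbb R))$ and
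$$N_\infty(\gamma,s)=\langle\alpha_\infty,s\rangle\,e(I_\infty)\,v_\infty^{-1}\operatorname{tr}\xi(\bar\gamma).$$

The product $N(\gamma,\kappa)=N^pN_pN_\infty$ depends on $s$ only through $\kappa$.

**Theorem 1.5.** *If $(G,X)$ is of abelian type and $m$ is large, then for suitable representatives $\gamma$,*
$$T(m,f)=\tau_K(G)\sum_{\gamma\in\Sigma/\!/\Lambda_1}\ \sum_{\kappa\in\mathfrak K(\gamma)}N(\gamma,\kappa).$$

Proposition 5.3 will show that the choice of representatives is immaterial.

## 2. Shimura varieties of Hodge type

From now on $(G,X)$ is of abelian type. We choose auxiliary data and recall Kisin's results for them.

**2.1.** Let $X^+$ be a connected component of $X$. By [Del79, §2.3], [Kis10, 3.4.13–3.4.14] and [Kis17, Lem. 4.6.6], there is a datum $(G_0,X_0)$ of Hodge type with the same adjoint datum and the following properties.

- $X^+$ is a component of $X_0$, the group $G_0$ is unramified at $p$, and its local reflex field lies in $E_{\mathfrak p}$.
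- $D=G_{0,\rm der}$ covers $G_{\rm der}$.
- The kernel $N$ of $G_{\rm sc}\to D$ is a product of groups $\operatorname{Res}_{F_i/\mathbb Q}\{\pm1\}$, one for each simple factor of type $\mathsf D^{\mathbb H}$.

The group $H^2(\mathbb Q,N)=\bigoplus_i\operatorname{Br}(F_i)[2]$ satisfies the local-global principle. By (G3), *a $D$-torsor with points over every $\mathbb Q_v$ has a rational point.*

**2.2.** Let $F$ be the compositum of the reflex field of $(G_0^{\rm ab},\mu)$ with an imaginary quadratic field split at $p$. It is a CM field unramified at $p$, and $F_{\mathfrak p}\subset E_{\mathfrak p}$. Let $(S,\mu)$ be its Serre torus, whose character group is generated by the CM types of $F$. The reflex norm gives a map $(S,\mu)\to(G_0^{\rm ab},\mu)$. Put
$$G'=G_0\times_{G_0^{\rm ab}}S.$$
Then $G'_{\rm der}=D$ and $G'^{\rm ab}=S$.

The representation $V_B$ of $S$ whose weights are the CM types is faithful, and it is $H_1$ of a polarized CM abelian variety $B$. Let $V_0$ give a Hodge embedding of $G_0$. The similitude characters of $V_0$ and $V_B$ agree on $G'$, because both are characters of $S$ pairing to $1$ with every Galois conjugate of $\mu$. So $V=V_0\oplus V_B$ makes $G'$ of Hodge type. After applying Zarhin's trick to each summand, we choose self-dual $\mathbb Z_{(p)}$-lattices in both such that $G'\to\mathrm{GL}(V_{\mathbb Z_{(p)}})$ is a closed immersion [Kis10, Lem. 2.3.1], [KMP16, Lem. 4.7].

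Finally, let $\widetilde G=(G'\times_{G^{\rm ad}}G)^0$ and $\widetilde S=\widetilde G/D$, so that
$$\widetilde G=G'\times_S\widetilde S.$$
It carries a Shimura datum mapping to those of $G'$ and $G$, with local reflex field $E_{\mathfrak p}$.

In §§2–3, $M$ denotes any of $G,G',\widetilde G$. We use the reductive models compatible with that of $G^{\rm ad}$. In each case $M=(D\times Z_M)/Z_D$. The map $D\to M$ is finite, so an element of $D(L)$ mapping into $M(W)$ lies in $D(W)$.

**2.3.** Let $\mathscr S^M$ be the integral canonical model over $\mathcal O_{E_{\mathfrak p}}$, with infinite level away from $p$ [Kis10], [KMP16]. The maps from $\widetilde G$ to $G'$ and $G$ induce morphisms of these models. At level $K^p$ the set of complex points is $M(\mathbb Z_{(p)})_+\backslash X^+\times M(\mathbb A_f^p)/K^p$.

Over $\mathbb Z_p^{\rm ur}$, the group $M(\mathbb A_f^p)$ permutes the components of $\mathscr S^M$ transitively. By construction [Kis10, §3.4], the neutral component $\mathscr S^+$ of $\mathscr S^{G'}$ is a profinite étale cover of the neutral component of $\mathscr S^M$. Since $S(\mathbb Z_{(p)})$ is discrete in $S(\mathbb A_f^p)$, the complex points of $\mathscr S^+$ are the $(h,d)$ with $d$ in the closure of $D(\mathbb Z_{(p)})_+$. The cover sends $(h,d)$ to $(h,d)$.

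Each $h\in X^+$ gives a polarized abelian variety $A_h$ over $\mathbb C\cong\overline{\mathbb Q}_p$, up to prime-to-$p$ isogeny, which contains $B$ as a direct factor. Let $\mathcal X$ be the set of $h$ for which $A_h$ has good reduction $\overline A_h$. It contains all special points. For $h\in\mathcal X$, let $[h,g]_M\in\mathscr S^M(\overline{\mathbb F}_p)$ be the reduction of $(h,g)$. The description of the cover gives the following.

**(M1)** Every point of $\mathscr S^M(\overline{\mathbb F}_p)$ is some $[h,g]_M$. On the neutral component one can take $g\in D(\mathbb A_f^p)$.

**(M2)** If $d\in D(\mathbb A_f^p)$ and $[h,1]_{G'}=[h',d]_{G'}$, then $[h,1]_G=[h',d]_G$.

**(M3)** If $[h,g]_G=[h',g']_G$ modulo $K^p$, there are $\gamma\in G(\mathbb Z_{(p)})_+$ and $d\in D(\mathbb A_f^p)$ with $[\gamma h,d]_{G'}=[h',1]_{G'}$ and $\gamma g\in dg'K^p$.

For (M1), use smoothness to lift the point. For (M3), compose the cover with translation by $g'$ and pass to level $K^p$. The resulting map is pro-étale, so the $\overline{\mathbb Z}_p$-point $(h,g)$ lifts to a point of $\mathscr S^+$ reducing to $[h',1]_{G'}$.

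**2.4.** We attach to each $h\in\mathcal X$ a Frobenius element $b_h$ in all three groups.

The isocrystal $D_{\rm cris}(V_pA_h)$ over $L$ carries the realizations of the $G'$-invariant tensors on $V$, and it contains the Dieudonné module of $\overline A_h$. We always replace a Dieudonné module by its inverse image under Frobenius. This turns the cocharacter $\sigma(\mu^{-1})$ of [Kis17] into $\mu^{-1}$. The lattice can be identified with $V_W$ compatibly with tensors, uniquely up to $G'(W)$. Frobenius then becomes $b_h\sigma$ with $b_h\in G'(W)\mu(p)^{-1}G'(W)$ [Kis17, §1.4.1].

Let $\lambda$ be a cocharacter of a $\mathbb Q_p$-torus $T$, defined over a finite extension $E'$. Compose the Lubin–Tate character of the inertia group of $E'$ with the norm of $\lambda$, and apply $D_{\rm cris}$. This gives a $T$-isocrystal $\mathbb D(T,\lambda)$, functorial in $(T,\lambda)$. It is a pushout of the isocrystal of the Lubin–Tate group, so its Kottwitz invariant is $-\lambda$. If $T$ is unramified, we take $E'$ unramified and push out the lattice as well. In an integral trivialization, Frobenius then has $w=-\lambda$.

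By the theory of complex multiplication, the isocrystal of $B$ is $\mathbb D(S,\mu)$. The lattices also agree, since the Dieudonné module extends to a tensor functor on lattices in crystalline representations [Kis10, Thm. 1.2.1], [KMP16, Thm. 2.12].

Fix an integral trivialization of $\mathbb D(\widetilde S,\mu)$, with Frobenius $b_{\widetilde S}$. It induces one for $B$. As $G'(W)\to S(W)$ is onto, we may choose the trivialization for each $A_h$ to extend this one. Then $(b_h,b_{\widetilde S})$ lies in $\widetilde G(L)$. We write $b_h$ also for this element and for its image in $G(L)$. In each group,
$$b_h\in M(W)\mu(p)^{-1}M(W).$$

**2.5.** Let $I'_{h,h'}$ be the $\mathbb Q$-scheme of quasi-isogenies $\overline A_h\to\overline A_{h'}$ preserving the étale and crystalline tensors, and put $I'_h=I'_{h,h}$. A point $f$ with values in a $\mathbb Q$-algebra $R$ has realizations
$$f^p\in G'(\mathbb A_f^p\otimes R),\qquad f_p\in G'(L\otimes R),\qquad f_p\,b_h\,\sigma(f_p)^{-1}=b_{h'}.\tag{1}$$
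We call a rational point $f$ *integral* if $f_p\in G'(W)$.

Suppose $g\in G'(R)$ conjugates $h$ to $h'$ over $R\otimes\mathbb R$. Then $g$ is an $R$-linear combination of morphisms of Hodge structures, so it lies in $\operatorname{Hom}(A_h,A_{h'})\otimes R$. Its reduction $\langle g\rangle\in I'_{h,h'}(R)$ satisfies $\langle g\rangle^p=g$. If $g$ is central, it is a combination of invariant tensors, so $\langle g\rangle_p=g$ too.

**Theorem 2.6** (Kisin). *Let $h,h'\in\mathcal X$, and take all points in $\mathscr S^{G'}$.*

1. *We have $[h,g]=[h',g']$ if and only if some integral $f\in I'_{h,h'}(\mathbb Q)$ satisfies $f^pg=g'$.*
2. *For each $y\in X_{G'}(b_h)$ there are $h''$ and $f\in I'_{h,h''}(\mathbb Q)$ with $f_py=1$.*
3. *If $\Phi[h,1]=[h',g']$, the Frobenius isogeny gives $f\in I'_{h,h'}(\mathbb Q)$ with $f^p=g'$ and $f_p\Phi(1)=1$.*
4. *The group $I'_h/Z_{G'}$ is anisotropic over $\mathbb R$. For $l\ne p$, the realization identifies $I'_{h,\mathbb Q_l}$ with the centralizer in $G'_{\mathbb Q_l}$ of any sufficiently divisible power of Frobenius.*

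*By (4), $I'_h$ is reductive of full rank, so $\nu_{b_h}$ is a central fractional cocharacter $\nu_h$ of it. Call a cocharacter $\mu_T$ of a maximal torus $T\subset I'_h$* admissible *if its crystalline realization is conjugate to $\mu$ and $\mu_T^\diamond=-\nu_h$.*

5. *Every maximal torus $T$ has an admissible cocharacter. For each admissible $\mu_T$ there are a rational embedding $i:T\to G'$, a point $h''\in X^+$ with $\mu_{h''}=i\mu_T$, and $f\in I'_{h,h''}(\mathbb Q)$ such that $ftf^{-1}=\langle i(t)\rangle$ for $t\in T$.*

Parts (1)–(3) are [Kis17, 1.4.4, 1.4.15, 2.1.3], part (4) is [Kis17, §2.1 and 2.3.2], and part (5) is [Kis17, 2.2.2, 2.2.5]. In (5) we have conjugated by $G'(\mathbb Q)$ to put $h''$ in $X^+$. The hypothesis $p>2$ of [Kis17] is removed by [KMP16], as stated in its introduction; [KSZ] relies on the same extension. See also [KMS22] and [DHKZ].

## 3. Isogenies in the case of abelian type

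The goal of this section is to extend Theorem 2.6 from $G'$ to $G$.

**3.1.** A point $f$ of $I'_{h,h'}$ restricts to a quasi-isogeny $\det f$ of $\overline B$. The torus $S$ acts faithfully on $\overline B$, and the $l$-adic realization of $\det f$ lies in $S$. So we obtain a morphism $\det:I'_{h,h'}\to S$ *defined over $\mathbb Q$*. Its realizations are the images of $f^p$ and $f_p$ in $S$. Define
$$I^D_{h,h'}=\det{}^{-1}(1),\qquad I^M_{h,h'}=(I^D_{h,h'}\times Z_M)/Z_D.$$
These schemes form groupoids on $\mathcal X$. Since $Z_M\to M^{\rm ab}$ is onto, we have
$$I^{G'}_{h,h'}=I'_{h,h'},\qquad I^{\widetilde G}_{h,h'}=I'_{h,h'}\times_S\widetilde S.$$
We write $I_{h,h'}=I^G_{h,h'}$ and $I_h=I_{h,h}$.

The realizations of $e\in I^D_{h,h'}$ lie in $D$. For $f=(e,z)$, put $f^p=e^pz$ and $f_p=e_pz$. Then (1) holds in $M$, and we call a rational $f$ integral if $f_p\in M(W)$. If $g\in M(R)$ conjugates $h$ to $h'$, write $g=dz$ locally on $R$ and put $\langle g\rangle=(\langle d\rangle,z)$. This does not depend on the decomposition, so it lies in $I^M_{h,h'}(R)$.

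**Lemma 3.2.** *Let $h\in\mathcal X$ and $\gamma\in M(\mathbb Q)_+$. Then $\gamma h\in\mathcal X$ and $\langle\gamma\rangle_p\in D(L)\gamma$. If $\gamma\in M(\mathbb Z_{(p)})_+$, then $\langle\gamma\rangle$ is integral.*

*Proof.* Write $\gamma=dz$ over $\overline{\mathbb Q}$. Then $d$ is an invertible element of $\operatorname{Hom}(A_h,A_{\gamma h})\otimes\overline{\mathbb Q}$. Hence the two abelian varieties are isogenous, and $\gamma h\in\mathcal X$. The element $\langle d\rangle_pd^{-1}\in D(L\otimes\overline{\mathbb Q})$ does not depend on the decomposition, so it lies in $D(L)$.

If $\gamma\in M(\mathbb Z_{(p)})$, take the decomposition over a finite faithfully flat $\mathbb Z_{(p)}$-algebra $R$. Then $d$ and $d^{-1}$ preserve $V_R$, so they are $R$-linear combinations of homomorphisms. Hence $\langle\gamma\rangle_p\in M(L)\cap M(W\otimes R)=M(W)$. ∎

**Lemma 3.3.** *Suppose $h$ factors through a maximal torus $T\subset G$. There is $u\in G(L)$ such that $u^{-1}\langle t\rangle_pu=t$ for $t\in T$, and such that $u^{-1}b_h\sigma(u)$ lies in $T(L)$ and has Kottwitz invariant $-\mu_h\in X_*(T)_{\Gamma_p}$.*

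*Proof.* Let $\widetilde T\subset\widetilde G$ be the corresponding maximal torus. By complex multiplication, the pushout of $\mathbb D(\widetilde T,\mu_h)$ to $G'$ is the isocrystal of $A_h$, equivariantly for $\widetilde T$. Its pushout to $\widetilde S$ is $\mathbb D(\widetilde S,\mu)$. The two identifications agree over $S$. So a trivialization of $\mathbb D(\widetilde T,\mu_h)$ differs from those chosen in §2.4 by an element of $(G'\times_S\widetilde S)(L)=\widetilde G(L)$. Let $u$ be its image in $G(L)$. ∎

Let $M^\flat\subset M(L)$ be the normal subgroup on which $w$ takes values in the image of $\pi_1(D)$. The Iwasawa decomposition gives $M^\flat=D(L)M(W)$.

**Proposition 3.4.** *Every $f\in I^M_{h,h'}(\mathbb Q)$ factors as*
$$f=e\circ\langle\gamma\rangle,\qquad\gamma\in M(\mathbb Q)_+,\quad e\in I^D_{\gamma h,h'}(\mathbb Q).$$
*If $f_p\in M^\flat$, one can take $\gamma\in M(\mathbb Z_{(p)})_+$.*

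*Proof.* Since $w(b_h)=w(b_{h'})$, equation (1) shows that $w(f_p)$ is $\sigma$-invariant. By (G1) it equals $w(\gamma_0)$ for some $\gamma_0\in M(\mathbb Q)_+$. Replacing $f$ by $f\langle\gamma_0\rangle^{-1}$ and using Lemma 3.2, we may assume $f_p\in M^\flat$.

Let $P$ be the scheme of triples $(e,z,d)\in I^D_{h,h'}\times Z_M\times D$ such that $(e,z)$ maps to $f$, taken modulo
$$(e,z,d)\sim(ec,c^{-1}z,dc),\qquad c\in Z_D.$$
It is a left $D$-torsor over $\mathbb Q$, with an equivariant map $\theta:P\to M$ given by $(e,z,d)\mapsto dz$. We produce local points of $P$.

*At $l\ne p$.* The triple $(e,z,e_l)$, where $e_l$ is the $l$-adic realization, does not depend on the choice of $(e,z)$. So it is a $\mathbb Q_l$-point.

*At $p$.* In the same way, $(e,z,e_p)$ is an $L$-point with image $f_p\in D(L)M(W)$. Translating it by $D(L)$ gives $x\in P(L)$ with $\theta(x)\in M(W)$. Write $\sigma(x)=ax$ with $a\in D(L)$. Then $a$ maps into $M(W)$, so $a\in D(W)$. By Lang's theorem, $a=\sigma(k)^{-1}k$ with $k\in D(W)$. Thus $kx\in P(\mathbb Q_p)$ and $\theta(kx)\in M(\mathbb Z_p)$.

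*At $\infty$.* Choose $(e,z)$ over $\mathbb C$. The complex conjugate of $e$ is $\bar e=ec$ for some $c\in Z_D(\mathbb C)$. Points of $I^D$ preserve polarizations, because $D\subset\mathrm{Sp}(V)$. Writing $*$ for the Rosati adjoint, we get $e^*\bar e=c$. By positivity of the Rosati involution, the left side is a positive Hermitian element of $\operatorname{End}(\overline A_h)\otimes\mathbb C$. As $c$ has finite order, $c=1$. So $(e,z,1)$ is a real point with central image.

By §2.1, $P$ has a rational point. By (G1) for $D$, we can choose one, $(e,z,d)$, close to the points found at $p$ and $\infty$. Then $\gamma=dz\in M(\mathbb Z_{(p)})_+$. The element $e\langle d\rangle^{-1}$ depends only on this point of $P$, so it is rational, and $f=(e\langle d\rangle^{-1})\langle\gamma\rangle$. ∎

**3.5.** Put $Y_h=X_G(b_h)\times G(\mathbb A_f^p)$. The groupoid of rational isogenies acts on these sets through its realizations. For $(y,g)\in Y_h$, we would like to define
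$$\Theta_h(y,g)=[h',f^pg]_G,\qquad\text{where }f\in I_{h,h'}(\mathbb Q)\text{ and }f_py=1.$$

**Theorem 3.6.** *The maps $\Theta_h$ are well defined and commute with $\Phi$ and $G(\mathbb A_f^p)$. They induce a bijection*
$$\coprod_hI_h(\mathbb Q)\backslash Y_h/K^p\ \xrightarrow{\ \sim\ }\ (\mathscr S^G/K^p)(\overline{\mathbb F}_p),$$
*where $h$ runs over $\mathcal X$ modulo rational isogeny.*

*Proof.* **(a) For each $y$, a suitable $f$ exists.** The element $w(y)$ is $\sigma$-invariant, since $w(y^{-1}b_h\sigma(y))=w(b_h)$. By (G1) and Lemma 3.2, after applying some $\langle\gamma\rangle$ we may assume that $y$ is represented by $d\in D(L)$.

Then $d\in X_{G'}(b_h)$, because the relative position can be computed in $G^{\rm ad}\times S$. Theorem 2.6(2) gives $f'\in I'_{h'',h}(\mathbb Q)$ with $f'_p\in dG'(W)$. Proposition 3.4 for $G'$ gives $f'=e\langle\gamma'\rangle$ with $\langle\gamma'\rangle$ integral. Hence $e_p\in dD(W)$, and we take $f=e^{-1}$.

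**(b) If $f\in I_{h,h'}(\mathbb Q)$ is integral, then $[h,1]_G=[h',f^p]_G$.** Write $f=e\langle\gamma\rangle$ with $\gamma\in G(\mathbb Z_{(p)})_+$. Then $e_p\in D(W)$, so $[\gamma h,1]_{G'}=[h',e^p]_{G'}$ by Theorem 2.6(1). By (M2),
$$[h,1]_G=[\gamma h,\gamma]_G=[h',e^p\gamma]_G.$$

By (a) and (b), the $\Theta_h$ are well defined and invariant under isogenies. By (M1) their images cover all points.

**(c) Injectivity.** By (a), it suffices to treat two points $(1,g)\in Y_h$ and $(1,g')\in Y_{h'}$ with the same image modulo $K^p$. Take $\gamma$ and $d$ as in (M3). Theorem 2.6(1) gives an integral $e\in I'_{\gamma h,h'}(\mathbb Q)$ with $e^p=d^{-1}$, and this forces $\det e=1$. Then $f=e\langle\gamma\rangle$ is integral and $f^pg\in g'K^p$.

**(d) Frobenius.** By (a), it suffices to prove $\Phi[h,1]_G=\Theta_h(\Phi(1),1)$. Deligne's reciprocity law [Del79, Thm. 2.6.3] says that $\Phi$ acts on the components of $\mathscr S^{\widetilde G}$ as translation by $t^{-1}$, where
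$$t=N_{E_{\mathfrak p}/\mathbb Q_p}\mu(p)\in\widetilde G(\mathbb Q_p).$$
Choose $\gamma\in\widetilde G(\mathbb Q)_+\cap\widetilde G(\mathbb Z_p)t$. Then $\Phi$ takes the neutral component to its translate by $\gamma\in\widetilde G(\mathbb A_f^p)$. By (M1),
$$\Phi[h,1]_{\widetilde G}=[h',d\gamma]_{\widetilde G}$$
for some $h'\in\mathcal X$ and $d\in D(\mathbb A_f^p)$.

Project this to $G'$, and let $f'$ be given by Theorem 2.6(3). Its étale realization shows that $\det f'$ is the image of $\gamma$ in $S$. So $f=(f',\gamma^{\rm ab})$ lies in $I^{\widetilde G}_{h,h'}(\mathbb Q)$, and $f^p=d\gamma$.

The element $f_pb_h\sigma(b_h)\cdots\sigma^{r-1}(b_h)$ is integral in $G'$ by the choice of $f'$. It is integral in $\widetilde S$ because $w(\gamma)=\sum_{i<r}\sigma^i\mu$ and $w(b_h)=-\mu$. Thus $f_p\Phi(1)=1$, and projecting to $G$ finishes the proof. ∎

**3.7.** By Theorem 2.6(4), $I_h$ is reductive of the same rank as $G$, and $I_h/Z=I'_h/Z_{G'}$ is anisotropic over $\mathbb R$. Define $\nu_h$ and admissible cocharacters for $I_h$ as in Theorem 2.6.

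The crystalline realization $I_{h,L}\to G_L$ determines a $G(\overline{\mathbb Q})$-conjugacy class $\Psi_h$ of embeddings $I_{h,\overline{\mathbb Q}}\to G_{\overline{\mathbb Q}}$, since such classes are unchanged by extension of algebraically closed fields. Every $f\in I_{h,h'}(\overline{\mathbb Q})$ carries $\Psi_h$ to $\Psi_{h'}$.

**Proposition 3.8.** *Theorem 2.6(5) holds with $G,I$ in place of $G',I'$, and the embedding $i$ is the restriction of a member of $\Psi_h$. The class $\Psi_h$ is $\Gamma$-stable and contains the $l$-adic realizations.*

*Proof.* Maximal tori $T\subset I_h$ and $T'\subset I'_h$ correspond, with $T/Z=T'/Z_{G'}$. So do their cocharacters conjugate to $\mu$. For such a cocharacter, the equation $\mu_T^\diamond=-\nu_h$ always holds in $G^{\rm ab}$ (respectively $S$), so it can be tested modulo the center. Thus admissible cocharacters correspond.

Theorem 2.6(5) gives $i'$, $h''$ and $f'$ for $T'$. Factor $f'^{-1}=e\langle\gamma\rangle$, and replace $(i',h'',f')$ by $(\operatorname{Int}(\gamma)i',\gamma h'',e^{-1})$. Now $f'$ lies in $I^D$ and so defines $f\in I_{h,h''}(\mathbb Q)$. The restriction of $i'$ to $T'\cap I^D_{h,h}$, together with the identity of $Z$, defines $i:T\to G$.

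On $T$, the $l$-adic realizations are conjugate to $i$ because $\langle t\rangle^p=t$. The crystalline realization is conjugate to $i$ by Lemma 3.3. Two embeddings of $I_h$ that agree on $T$ have the same roots, hence the same image, and they differ by conjugation by an element of $T$. Since $i$ is rational, the remaining assertions follow. ∎

## 4. Proof of the point counting formula

We classify the Frobenius structures in a given stable class, and then sum over them.

**4.1.** Pull back $G_1\to G$ along $\psi\in\Psi_h$. If $\psi'=\operatorname{Int}(g)\psi$, then $\operatorname{Int}(g)$ identifies the two pullbacks. This identification does not depend on $g$. Indeed, an element centralizing $\psi(I_h)$ lies in each of its maximal tori, and so centralizes their preimages in $G_1$.

By descent we obtain a central extension $I_{h,1}$ of $I_h$ by $Z_1$ over $\mathbb Q$. Each $\psi$ lifts to an embedding $\psi_1:I_{h,1}\to G_1$, and the induced map $I_{h,1}\to G_1^{\rm ab}$ is rational. Conjugation by points of $I_{h,h'}(\overline{\mathbb Q})$ lifts $\Gamma$-equivariantly to these extensions.

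A *pair* $(h,\epsilon)$ consists of $h\in\mathcal X$ and $\epsilon\in I_{h,1}(\mathbb Q)$ with $\operatorname{val}(\bar\epsilon)=n\nu_h$. The element $\epsilon$ is automatically semisimple, since $I_h/Z$ is anisotropic. An isomorphism of pairs is a rational isogeny carrying $\epsilon$ to $\epsilon'$. The *class* of a pair is the geometric conjugacy class of $\psi_1(\epsilon)$.

A pair is *special* if $h$ factors through a maximal torus $T\subset G$ and $\epsilon$ lies in its preimage $T_1$, embedded in $I_{h,1}$ through $t\mapsto\langle t\rangle$. In that case $\nu_h=-\mu_h^\diamond$ by Lemma 3.3. By Proposition 3.8 every pair is isomorphic to a special one, so its class lies in $\Sigma$.

**Lemma 4.2.** *Let $(h,\epsilon)$ be a pair, and let $J$ be the centralizer of $\epsilon$ in $I_{h,1}$. Then $\psi_1(J)$ is the full centralizer of $\psi_1(\epsilon)$ in $G_1$.*

*Proof.* Let $T\subset I_h$ be a maximal torus containing $\bar\epsilon$, and let $\alpha\in X^*(T/Z)$ be a root of $G$ with $\alpha(\bar\epsilon)=1$. We must show that $\alpha$ is a root of $I_h$. Let $\pi\in I'_h(\mathbb Q)$ be a power of the Frobenius endomorphism; it is central, so it has an image in $T/Z$. By Theorem 2.6(4), it suffices to show that $\alpha(\pi)$ is a root of unity.

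This number is a ratio of two Frobenius eigenvalues, so it has absolute value $1$ at every place not above $p$. For $\tau\in\Gamma$ we have $({}^\tau\alpha)(\bar\epsilon)=1$, hence $\langle{}^\tau\alpha,\nu_h\rangle=0$. By Lemma 1.3, $\operatorname{val}(\pi)$ is a multiple of $\nu_h$. So $\tau(\alpha(\pi))=({}^\tau\alpha)(\pi)$ is a $p$-adic unit for every $\tau$, and Kronecker's theorem applies. ∎

Let $\mathrm{Tw}(J)$ be the set of classes in $H^1(\mathbb Q,J)$ that are trivial in $H^1(\mathbb R,J)$ and in $H^1(\mathbb Q,G_1^{\rm ab})$. It injects into $H^1(\mathbb Q,J/Z_1)$, because $H^1(\mathbb Q,Z_1)=1$.

**Theorem 4.3.** *Fix a pair $(h,\epsilon)$ with centralizer $J$. For every pair $(h',\epsilon')$ of the same class, some $f\in I_{h,h'}(\overline{\mathbb Q})$ carries $\epsilon$ to $\epsilon'$. The cocycles $f^{-1}\,{}^\tau f$ give a bijection from the isomorphism classes of such pairs onto $\mathrm{Tw}(J)$.*

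*Proof.* Choose $\psi\in\Psi_h$ and $\psi'\in\Psi_{h'}$ with $\psi_1(\epsilon)=\psi'_1(\epsilon')$. By Lemma 4.2 and the $\Gamma$-stability of the two classes, $\psi_1'^{-1}\psi_1:J\to J'$ is an inner twisting. By (G2) for $J^{\rm ad}$, we may change $\psi$ by an inner automorphism of $J$ so that this twisting is rational on a maximal torus $T_1\subset J$.

Then $T=T_1/Z_1$ is a maximal torus of both $I_h$ and $I_{h'}$. On it we have $\psi=\psi'$ and $\epsilon=\epsilon'$, and therefore $\nu_h=\nu_{h'}$. So a cocharacter $\mu_T$ admissible for $h$ is also admissible for $h'$. Apply Proposition 3.8 to both. We may then assume that the pairs are special, given by rational embeddings $i$ and $i'=\operatorname{Int}(g)i$ of $T_1$, where
$$g\in G_1(\overline{\mathbb Q}),\qquad\mu_h=i\mu_T,\qquad\mu_{h'}=i'\mu_T.$$

Take $f=\langle\bar g\rangle$. Its cocycle lifts to $g^{-1}\,{}^\tau g\in i(T_1)$, which is trivial in $G_1^{\rm ab}$. Since $h$ and $h'$ are conjugate under $G_1(\mathbb R)$, this cocycle is trivial over $\mathbb R$ in the centralizer of $h$. By (G4) it is trivial over $\mathbb R$ in $T_1$. So its class lies in $\mathrm{Tw}(J)$.

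The isogenies carrying $\epsilon$ to $\epsilon'$ form a $J/Z_1$-torsor. Two pairs are isomorphic exactly when their torsors are, so the map is injective.

Conversely, let $\beta\in\mathrm{Tw}(J)$. By (G2) and (G4), it comes from a class in a maximal torus $T_1\subset J$ that is trivial at $\infty$. By Proposition 3.8 we may assume that $(h,\epsilon)$ is special for $T_1\subset G_1$. By (G3) the cocycle is $g^{-1}\,{}^\tau g$ with $g\in G_1(\overline{\mathbb Q})$, and triviality at $\infty$ gives $g\in G_1(\mathbb R)T_1(\mathbb C)$. After multiplying on the left by an element of $G_1(\mathbb Q)$, we have $g\in G_1(\mathbb R)^+T_1(\mathbb C)$. Then $\operatorname{Int}(g)$ is rational on $T_1$, and $(\operatorname{Int}(g)h,\operatorname{Int}(g)\epsilon)$ is a special pair mapping to $\beta$. ∎

**Lemma 4.4.** *Let $\gamma\in\Sigma$. If $\Omega(\gamma,b)\neq0$ for some $b\in\mathcal B(\gamma)$, then $\gamma$ is the class of a pair.*

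*Proof.* We follow [LR87, Lem. 5.10–5.12]. Choose a maximal torus $T_1\subset I_0$ over $\mathbb Q$ that is elliptic in $I_0$ at $p$ and $\infty$, and put $T=T_1/Z_1$. Since $b$ is basic, we may take $b\in T_1(L)$ [Kot85, Prop. 5.3].

We first find $\mu_T\in X_*(T)$ conjugate to $\mu$ with $\mu_T^\diamond=-\nu_{\bar b}$. Let $C$ be the centralizer in $G_{\mathbb Q_p}$ of the split part of $T_{\mathbb Q_p}$. For this local step we may conjugate by $G(\mathbb Q_p)$ and assume that $C$ is a Levi factor of a parabolic subgroup $CU$ over $\mathbb Z_p$.

By the Iwasawa decomposition, the nonempty set $X_G(\bar b)$ has a point $cu$ with $c\in C(L)$ and $u\in U(L)$. Say $c^{-1}\bar b\sigma(c)\in C(W)\lambda(p)^{-1}C(W)$. Then $\lambda(p)^{-1}U(L)$ meets $G(W)\mu(p)^{-1}G(W)$. As $\mu$ is minuscule, $\lambda$ is conjugate to $\mu$. Let $\mu_T\in X_*(T)$ be $C$-conjugate to $\lambda$. Both $\mu_T^\diamond$ and $-\nu_{\bar b}$ are central in $C$, and they agree in $\pi_1(C)_{\mathbb Q}$, so they are equal.

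Some $h_0\in X^+$ factors through the elliptic torus $T_{\mathbb R}$. Write $\mu_{h_0}=\operatorname{Int}(a)\mu_T$, with $a\in G_{\rm sc}(\mathbb C)$ normalizing $T$. The Weyl group of an elliptic torus is defined over $\mathbb R$, so $a^{-1}\,{}^\tau a$ defines a class in $H^1(\mathbb R,T_{\rm sc})$. This class comes from $H^1(\mathbb Q,T_{\rm sc})$, as real classes of tori always do. By (G3) the lift is $g^{-1}\,{}^\tau g$ with
$$g\in G_{\rm sc}(\overline{\mathbb Q})\cap G_{\rm sc}(\mathbb R)\,a\,T_{\rm sc}(\mathbb C).$$
Then $\operatorname{Int}(g)$ is rational on $T_1$, and $\operatorname{Int}(g)\mu_T=\mu_h$ for some $h\in X^+$. Since $-n\mu_T^\diamond=\operatorname{val}(\bar\gamma)$, we obtain a special pair $(h,\operatorname{Int}(g)\gamma)$. ∎

**4.5. Proof of Theorem 1.5.** By linearity, take $f^p=1_{K^pg^{-1}K^p}$ with $\operatorname{vol}(K^p)=1$. Put $K^p_g=K^p\cap gK^pg^{-1}$.

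**Step 1: fixed points.** The cohomology may be computed on the special fiber [LaS18, Cor. 4.6]. For large $m$, Fujiwara's theorem [Fuj97] writes $T(m,f)$ as a sum over the points $x$ of level $K^p_g$ with $\Phi^mx=xg$ modulo $K^p$. If a lift of $x$ to infinite level satisfies $\Phi^m\tilde x=\tilde xgk$ with $k\in K^p$, the local term is $\operatorname{tr}\xi((gk)_\ell^{-1})$ [Kot92, §16].

The group $I_h(\mathbb Q)/\Lambda=I_{h,1}(\mathbb Q)/\Lambda_1$ acts freely on $Y_h/K^p$. Indeed, an element with a fixed point lies in a compact subgroup of $I_h(\mathbb A_f)$. It therefore has finite order modulo $Z$, since $(I_h/Z)(\mathbb R)$ is compact. By neatness it is central, and then it lies in $\Lambda$.

For $\epsilon\in I_{h,1}(\mathbb Q)$, put
$$Y^\epsilon=\{y\in Y_h/K^p_g:\Phi^my=\epsilon yg\text{ in }Y_h/K^p\}.$$
By Lemma 1.3 this set is empty unless $(h,\epsilon)$ is a pair. By freeness, a point $y$ determines $\epsilon$ up to $\Lambda_1$. So Theorem 3.6 identifies the fixed points with the quotient of $\coprod_{(h,\epsilon)}J(\mathbb Q)\backslash Y^\epsilon$ by a free action of $\Lambda_1$, the union being over isomorphism classes of pairs. The element $(gk)^{-1}$ above is conjugate to $\bar\epsilon^{\,p}$. Therefore
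$$T(m,f)=\sum_{\gamma\in\Sigma/\!/\Lambda_1}\operatorname{tr}\xi(\bar\gamma)\sum_{(h,\epsilon)\text{ of class }\gamma}\#\bigl(J(\mathbb Q)\backslash Y^\epsilon\bigr).\tag{2}$$

If no pair has class $\gamma$, then all $N(\gamma,\kappa)$ vanish by Lemma 4.4. Otherwise, choose the representative $\gamma\in T_1(\mathbb Q)$ to be part of a special pair $(h,\gamma)$. Its centralizer $J$ is an inner form of $I_0$. By Theorem 4.3, the inner sum in (2) is indexed by $\beta\in\mathrm{Tw}(J)$.

**Step 2: the term of a twist.** Away from $p$, the realization of $(h,\gamma)$ is $\bar\gamma$ itself. At $p$, by Lemma 3.3, it is conjugate to $(\bar\gamma,\bar b_0)$, where $b_0\in T_1(L)$ has Kottwitz invariant $-\mu_{h,1}$. In particular $b_0\in\mathcal B(\gamma)$. By Lemma 4.2, the realizations identify $J$ with $I_0$ over $\mathbb A_f^p$ and with $J_{b_0}$ over $\mathbb Q_p$.

Let $(h',\epsilon')$ be the twist by $\beta$, with centralizer $J'$, and let $f$ be as in Theorem 4.3. Conjugation by $f^p$ shows that the realization of $\epsilon'$ away from $p$ is $\gamma_{\beta^p}$.

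At $p$, Steinberg's theorem lets us take $f$ over $\mathbb Q_p^{\rm ur}$, with its cocycle lifted to $a_\tau\in J(\mathbb Q_p^{\rm ur})$. Let $u\in G(L)$ be the crystalline realization of $f$. Equation (1), applied to ${}^\sigma f=f\bar a_\sigma$, reads
$$u^{-1}b_{h'}\sigma(u)=\bar a_\sigma b_h.$$
So the realization at $p$ is $(\bar\gamma,\bar b_\beta)$, where $b_\beta=a_\sigma b_0\in\mathcal B(\gamma)$. We have $\kappa_{I_0}(b_\beta)=\kappa_{I_0}(b_0)+\beta_p$ [Kot85, Rmk. 5.7]. Computing $\alpha_\infty$ with the same $h$, we obtain
$$\langle\alpha_p(b_\beta),s\rangle\,\langle\alpha_\infty,s\rangle=\langle\beta_p,s\rangle.\tag{3}$$

Put $\bar J'=J'/Z_1$. The group $\bar J'(\mathbb A_f)$ acts on $Y^{\epsilon'}$ with compact open stabilizers, and the mass of this action is $O_{\gamma_{\beta^p}}(f^p)\,\Omega(\gamma,b_\beta)$. Since $\bar J'(\mathbb Q)/\Lambda$ acts freely, the number of $J'(\mathbb Q)$-orbits is this mass multiplied by
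$$\operatorname{vol}\bigl(\bar J'(\mathbb Q)Z_K\backslash\bar J'(\mathbb A_f)\bigr)=\tau_K(\bar J')\,v_\infty^{-1}.$$
Inner forms have equal Tamagawa numbers [Kot88], so
$$\#\bigl(J'(\mathbb Q)\backslash Y^{\epsilon'}\bigr)=\tau_K(I_0/Z_1)\,v_\infty^{-1}\,O_{\gamma_{\beta^p}}(f^p)\,\Omega(\gamma,b_\beta).\tag{4}$$

**Step 3: Fourier inversion.** By (G3), $\mathrm{Tw}(J)$ is the group of classes in $\ker(H^1_{\rm ab}(\mathbb Q,I_0)\to H^1_{\rm ab}(\mathbb Q,G_1))$ that vanish at $\infty$. The local-global exact sequence [Lab99, Prop. 1.8.4] says that the image of
$$\mathrm{Tw}(J)\longrightarrow\mathfrak D^p\oplus\mathfrak D_p$$
is the annihilator of $\mathfrak K(\gamma)$. The kernel is $\ker(\ker^1(\mathbb Q,I_0)\to\ker^1(\mathbb Q,G_1))$. Let $c$ be its order. Neither this kernel nor $\mathfrak K(\gamma)$ changes on dividing by $Z_1$, so Kottwitz's Tamagawa number identity [Kot86, p. 395], [Kot88] gives
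$$c\,\tau_K(I_0/Z_1)=\tau_K(G)\,|\mathfrak K(\gamma)|.$$

For $\beta\in\mathrm{Tw}(J)$ we have $e(I_{\beta^p})e(J_{b_\beta})e(I_\infty)=1$, since these groups are the localizations of $J'$. Insert this sign in (4), and detect the image of $\mathrm{Tw}(J)$ by averaging over $\mathfrak K(\gamma)$. The term of $\gamma$ in (2) becomes
$$\tau_K(G)\,\frac{e(I_\infty)\operatorname{tr}\xi(\bar\gamma)}{v_\infty}\sum_{\kappa}\ \sum_{\beta\in\mathfrak D^p\oplus\mathfrak D_p}\langle\beta,\kappa\rangle\,e(I_{\beta^p})\,e(J_{b_\beta})\,O_{\gamma_{\beta^p}}(f^p)\,\Omega(\gamma,b_\beta).$$
As $\beta_p$ runs over $\mathfrak D_p$, the translate $b_\beta$ of $b_0$ runs once over $\mathcal B(\gamma)$. By (3), the expression equals $\tau_K(G)\sum_\kappa N(\gamma,\kappa)$. ∎

## 5. Stabilization

Theorem 1.5 is written on $G_1$, whose derived group is simply connected. So Kottwitz's local identities apply, and it remains to average them over $Z_1$.

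**5.1.** The elliptic endoscopic data of $G$ and $G_1$ correspond bijectively, with the same outer automorphism groups. This holds because $\widehat G_1=\widehat G\,Z(\widehat G_1)$ and $H^1(\cdot,Z(\widehat G))\to H^1(\cdot,Z(\widehat G_1))$ is injective, both locally and globally.

Write a datum as $\mathfrak e=(H_1,s,\eta)$, with $s\in\widehat G$ and $\eta:{}^LH_1\to{}^LG_1$, and put $H=H_1/Z_1$. The terms of Theorem 1 are
$$\iota(\mathfrak e)=\frac{\tau(G)}{\tau(H)\,|\mathrm{Out}(\mathfrak e)|},\qquad ST^{H_1}_{\rm ell}(\varphi)=\tau_K(H)\sum_{\gamma_H\in\Sigma_{\rm ell}(H_1)/\!/\Lambda_1}\bar\iota(\gamma_H)^{-1}SO_{\gamma_H}(\varphi).$$
Here $\Sigma_{\rm ell}(H_1)$ is the set of elliptic stable classes in $H_1(\mathbb Q)$, and $\bar\iota(\gamma_H)$ is the number of rational points of the component group of the centralizer.

We use the transfer factors $\Delta$ of [Kot90], normalized to satisfy the product formula. There is an automorphic character $\lambda$ of $Z_{G_1}(\mathbb A)$ with $\Delta(z\gamma_H,z\gamma)=\lambda(z)\Delta(\gamma_H,\gamma)$. The function $f^{H_1}$ is the product of the three functions below. It transforms under the preimage of $Z_KZ(\mathbb R)$ by the product of $\lambda$ and the central character of $\xi$ at $\infty$, which is trivial on $\Lambda_1$.

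In the following identities, $\gamma_H$ is semisimple and $(G_1,H_1)$-regular, and $\gamma$ is an image of it in $G_1$.

**Away from $p$ and $\infty$.** The function $f^{H_1,p}$ is a transfer of $f^p$, viewed as a function on $G_1(\mathbb A_f^p)$. It is obtained by transferring a compactly supported lift [LS90], [Wal97], [Ngo10] and averaging against $\lambda^{-1}$. Its stable orbital integral vanishes if $\gamma_H$ has no local image. Otherwise
$$SO_{\gamma_H}(f^{H_1,p})=\Delta^p(\gamma_H,\gamma)\,N^p(\gamma,s).\tag{5}$$

**At $\infty$.** The function $f^{H_1}_\infty$ is the combination of pseudo-coefficients constructed in [Kot90, §7]. It is zero if the elliptic maximal tori of $G_{\mathbb R}$ do not come from $H_{\mathbb R}$. Its stable orbital integral vanishes if $\gamma_H$ has no elliptic image. Otherwise
$$SO_{\gamma_H}(f^{H_1}_\infty)=\Delta_\infty(\gamma_H,\gamma)\,N_\infty(\gamma,s).\tag{6}$$
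It also vanishes at semisimple elements that are not $(G_1,H_1)$-regular [Mor10, Prop. 3.3.4, Rmk. 3.3.5].

**At $p$.** Let $\phi_1$ be the characteristic function of $G_1(\mathbb Z_{p^n})\mu_1(p)^{-1}G_1(\mathbb Z_{p^n})$. If $\delta\in G_1(\mathbb Q_{p^n})$ has norm $\gamma\in G_1(\mathbb Q_p)$, choose $x\in G_1(L)$ with $x\,\delta\sigma(\delta)\cdots\sigma^{n-1}(\delta)\,x^{-1}=\gamma$, and put $b_\delta=x\delta\sigma(x)^{-1}\in B(I_0)$. Summing over the $\sigma$-conjugacy classes of norm $\gamma$ that meet the support of $\phi_1$, put
$$\Xi(\gamma,s)=\sum_\delta\langle\alpha_p(b_\delta),s\rangle\,e(J_{b_\delta})\,TO_\delta(\phi_1).$$

If $H$ is unramified at $p$, Kottwitz [Kot90, §7] constructs from the Satake transform of $\phi_1$ a function $\varphi_p$ on $H_1(\mathbb Q_p)$. It satisfies
$$SO_{\gamma_H}(\varphi_p)=\Delta_p(\gamma_H,\gamma)\,\Xi(\gamma,s).\tag{7}$$
This is the twisted fundamental lemma [LMW18], [LW17], in the form given in Kottwitz's appendix to [Mor10]; see [KS12, §5.6] for the signs. We put
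$$f^{H_1}_p(x)=\int_{Z_1(\mathbb Q_p)}\lambda(z)^{-1}\varphi_p(zx)\,dz,\qquad\operatorname{vol}Z_1(\mathbb Z_p)=1.$$
If $H$ is ramified at $p$, we put $f_p^{H_1}=0$.

**Lemma 5.2.** *In both cases, $SO_{\gamma_H}(f_p^{H_1})=\Delta_p(\gamma_H,\gamma)\,N_p(\gamma,s)$.*

*Proof.* Suppose first that $H$ is unramified. By (7), we must show that $\int_{Z_1(\mathbb Q_p)}\Xi(z\gamma,s)\,dz=N_p(\gamma,s)$.

Let $b\in I_0(L)$. By Lang's theorem, $\gamma^{-1}(b\sigma)^n$ fixes a point of $G_1(L)/G_1(W)$ if and only if it is $G_1(L)$-conjugate to $\sigma^n$. This happens exactly when $b=b_\delta$ for some $\delta$, which is then unique up to $\sigma$-conjugacy. The fixed points are identified with $G_1(\mathbb Q_{p^n})/G_1(\mathbb Z_{p^n})$, so $TO_\delta(\phi_1)$ is the mass of
$$X(\gamma,b)=\{y\in X_{G_1}(b):\gamma y=\Phi^my\};$$
compare [Kot84, §§1.4–1.5]. Thus $\Xi(\gamma,s)$ is a sum over $b\in B(I_0)$ of signed masses of these sets. By Lemma 1.3, $X(z\gamma,b)$ is empty unless $b\in\mathcal B(\gamma)$.

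For $b\in\mathcal B(\gamma)$, we claim that $X_{G_1}(b)\to X_G(\bar b)$ is a torsor under $Z_1(\mathbb Q_p)/Z_1(\mathbb Z_p)=X_*(Z_1)^\sigma$. The lifts to $G_1(L)/G_1(W)$ of a point of $X_G(\bar b)$ form an $X_*(Z_1)$-torsor. A lift has relative position $-\mu_1+\chi$ with $\chi\in X_*(Z_1)$, and translating it by $\chi'$ adds $(\sigma-1)\chi'$ to $\chi$. Since $\kappa_{G_1}(b)=-\mu_1$, the element $\chi$ vanishes in $\pi_1(G_1)_\sigma$. It is therefore torsion in $X_*(Z_1)_\sigma$, which is torsion-free. This proves the claim.

Consequently the preimage of $\{y\in X_G(\bar b):\bar\gamma y=\Phi^my\}$ is the disjoint union of the sets $X(z\gamma,b)$, for $z\in Z_1(\mathbb Q_p)/Z_1(\mathbb Z_p)$. Their masses add up to $\Omega(\gamma,b)$, as required.

Now suppose that $H$ is ramified. We use Kottwitz's argument, whose twisted form also appears in [KSZ]. The proof of [Kot86, Prop. 7.5] produces $k\in G^{\rm ad}(\mathbb Z_p)$ whose image $a$ under
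$$G^{\rm ad}(\mathbb Q_p)\to H^1(\mathbb Q_p,Z_{G_1})\to H^1(\mathbb Q_p,I_0)$$
satisfies $\langle a,s\rangle\ne1$. Apply $\operatorname{Int}(k)$ to $(\gamma,b)$ and conjugate $\operatorname{Int}(k)\gamma$ back to $\gamma$ by an element of $G_1(L)$. This translates $b$ by $a\in\mathfrak D_p$. It preserves $J_b$ and $\Omega(\gamma,b)$, because $\operatorname{Int}(k)$ preserves $G(W)$ and the class of $\mu$. Hence $N_p=\langle a,s\rangle N_p$, and so $N_p=0$. ∎

**Proposition 5.3.** *Let $\gamma_H\in H_1(\mathbb Q)$ be semisimple. If it is $(G_1,H_1)$-regular and has an $\mathbb R$-elliptic image $\gamma\in G_1(\mathbb Q)$, then*
$$SO_{\gamma_H}(f^{H_1})=N(\gamma,\kappa),$$
*where $\kappa$ is the image of $s$. Otherwise $SO_{\gamma_H}(f^{H_1})=0$.*

*Proof.* For the first assertion, multiply (5), (6) and Lemma 5.2, and use the product formula for $\Delta$.

If the stable orbital integral is nonzero, then $\gamma_H$ is $(G_1,H_1)$-regular and has an image in $G_1(\mathbb A)$ that is elliptic at $\infty$. As in [Kot90, p. 188], ellipticity lets us kill the obstruction to rationality by moving this image within its stable class at one finite place. By [Kot86, Thm. 6.6] there is then a rational image. ∎

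**5.4. Proof of Theorem 1.** By [Kot86, Lem. 9.7], each $(\gamma,\kappa)$ with $\gamma\in\Sigma$ arises from exactly one elliptic datum $\mathfrak e$, and from exactly $|\mathrm{Out}(\mathfrak e)|$ stable classes of $(G_1,H_1)$-regular elliptic elements $\gamma_H$. This correspondence commutes with translation by $\Lambda_1$. These $\gamma_H$ have connected centralizers [Kot86, Lem. 3.2], so $\bar\iota(\gamma_H)=1$.

We also have $\iota(\mathfrak e)\tau_K(H)=\tau_K(G)/|\mathrm{Out}(\mathfrak e)|$. Proposition 5.3 therefore gives
$$\sum_{\mathfrak e}\iota(\mathfrak e)\,ST^{H_1}_{\rm ell}(f^{H_1})=\tau_K(G)\sum_{\gamma\in\Sigma/\!/\Lambda_1}\ \sum_{\kappa\in\mathfrak K(\gamma)}N(\gamma,\kappa).$$
By Theorem 1.5, the right side is $T(m,f)$ for all large $m$. ∎
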